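\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

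\begin{document}

\title[No critical phase for monitored free fermions]{No critical phase for continuously monitored free fermions in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider free fermions hopping on a ring, with all occupation numbers measured continuously in time. It has been debated whether weak monitoring produces a critical phase with logarithmic entanglement. We prove that it does not, at any positive measurement rate. Starting from infinite temperature, the conditional variance of the particle number per site is $O(t^{-1}(\log t)^{-1/54})$, whereas a critical phase would give order $t^{-1}$. We give two applications at large times: (i) the density structure factor is $o(|k|)$; (ii) every R\'enyi entropy of order $\alpha>1$ of an interval of length $\ell$ is $O((\log \ell)^{107/108})$ in expectation. The proof adapts to the conditional state the It\^o hierarchy that Gu and Henderson derived for directed polymers.
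\end{abstract}

\maketitle

\section{Introduction}

When a quantum many-body system is watched by an observer, its unitary dynamics creates entanglement and the measurements remove it. The competition can produce a phase transition as the measurement rate varies \cite{LCF,SRN}. The transition is visible in the entanglement of the conditional state, and also in the speed at which a mixed state purifies \cite{GuHu}. We refer to \cite{FKNV} for a review.

The basic example with a conserved charge is the tight-binding chain with continuously measured occupation numbers. Cao, Tilloy and De Luca \cite{CTD} argued that its entanglement obeys an area law at every measurement rate. Alberton, Buchhold and Diehl \cite{ABD} then reported a \emph{critical phase} at weak monitoring, in which the entropy of an interval of length $\ell$ grows like $\log\ell$ and density correlations decay like $\ell^{-2}$. A Kosterlitz--Thouless theory of the associated transition was proposed in \cite{BMAD}. Later work \cite{CTKC,PPGM,FPBN} pointed the other way. In particular, the replica sigma models of \cite{PPGM,FPBN} predict that the logarithm is a transient, which ends at a length that is exponentially large in the inverse measurement rate. Simulations cannot reach such lengths at small rates, and the replica limit is not rigorous. To our knowledge, neither scenario has been excluded by a proof.

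In this paper we rule out the critical phase. The conditional state is the normalized solution of a linear equation with multiplicative noise that is white in time. The endpoint density of a directed polymer has the same structure, and we follow the approach that Gu and Henderson \cite{GH} took to it. We apply It\^o's formula to the normalized solution, choose test functions that cancel the linear part of the resulting hierarchy, and control the nonlinear terms by inequalities in place of a closure assumption.

\subsection{Main result}

Let $L$ be a positive multiple of $4$, and let $c_x$, $x\in\Z_L=\Z/L\Z$, be fermionic annihilation operators. Set
\[
n_x=c_x^\dagger c_x,\qquad N=\sum_x n_x,\qquad H=J\sum_x(c_{x+1}^\dagger c_x+c_x^\dagger c_{x+1}),\qquad J>0 .
\]
We choose the unit of time so that the measurement rate is $1$. Thus weak monitoring means large $J$. The density matrix $\omega_t$, conditioned on the measurement record, solves
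\begin{equation}\label{e.sme}
d\omega_t=\Big(-i[H,\omega_t]-\tfrac12\sum_x[n_x,[n_x,\omega_t]]\Big)dt+\sum_x\big(\{n_x,\omega_t\}-2\la n_x\ra_t\,\omega_t\big)dB_x .
\end{equation}
Here the $B_x$ are independent standard Brownian motions and $\la X\ra_t=\Tr X\omega_t$. For pure states, \eqref{e.sme} is the quantum state diffusion studied in \cite{CTD,ABD}. We write $\bfE$ for the expectation over the noise and the initial state, and
\[
\Var_t(X)=\la X^\dagger X\ra_t-|\la X\ra_t|^2 .
\]

For $\rho\in[0,1]$, let $\omega^\rho$ be the infinite temperature state, in which the sites are occupied independently with probability $\rho$. Define
\[
s(t)=L^{-1}\,\bfE\Var_t(N)\qquad\text{for the solution with }\omega_0=\omega^\rho .
\]
This is the observer's remaining uncertainty about the conserved charge, per site. Jensen's inequality gives $s(t)\le 1/(4t)$; a purification bound of this type for free fermions is due to Fidkowski, Haah and Hastings \cite{FHH}. A critical phase would have $s(t)\asymp1/t$ for $1\ll t\ll L$. Our main result says that this never happens.

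\begin{theorem}\label{t.main}
For every $J>0$ there is $C=C(J)$ such that, for all $L$, $\rho$ and $2\le t\le L$,
\[
s(t)\le \frac{C}{t\,(\log t)^{1/54}} .
\]
\end{theorem}

\subsection{Applications to correlations and entanglement}

For $k\in\Lambda_L=\frac{2\pi}{L}\Z\cap(-\pi,\pi]$, the conditional structure factor is
\[
\cS_t(k)=L^{-1}\Var_t\Big(\sum_x e^{ikx}n_x\Big).
\]
In a critical phase it would be of order $|k|$ at large times.

\begin{theorem}\label{t.sf}
Let $\omega_0$ be a random state, independent of the noise, with $\bfE\,\omega_0=\omega^\rho$. There is $C=C(J)$ such that, for $k\in\Lambda_L$ with $0<|k|\le\frac12$ and all $t\ge1/|k|$,
\[
\bfE\,\cS_t(k)\le C|k|\Big(\log\frac1{|k|}\Big)^{-1/108}.
\]
\end{theorem}

For an interval $I\subset\Z_L$, let $\omega_{t,I}$ be the restriction of $\omega_t$ to $I$, and let
\[
S_\alpha(t,I)=(1-\alpha)^{-1}\log\Tr\omega_{t,I}^\alpha
\]
be its R\'enyi entropy. In a critical phase all these entropies would grow like $\log|I|$.

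\begin{theorem}\label{t.ent}
Let $\alpha>1$. There is $C=C(J,\alpha)$ such that the following hold for every interval $I$ with $\ell\in[2,L/2]$ sites.

(i) If $\omega_0$ is the pure state given by independent Bernoulli$(\rho)$ occupation numbers, then
\[
\bfE\,S_\alpha(t,I)\le C(\log\ell)^{107/108}\qquad\text{for all }t\ge\ell .
\]

(ii) If $\omega_0$ is any Slater determinant, then
\[
\limsup_{t\to\infty}\frac1L\sum_{x\in\Z_L}\bfE\,S_\alpha(t,I+x)\le C(\log\ell)^{107/108}+e^{C\ell}L^{-1/4}.
\]
\end{theorem}

Part (i) includes the half chain. Part (ii) includes the N\'eel state, the usual starting point of simulations. That state has period $2$, so the expected entropy of a single interval is at most twice the spatial average. Its stationary entropy is therefore $o(\log\ell)$ in the thermodynamic limit.

\subsection{Discussions}

Let $Q_n(t)=\bfE[\omega_t^{\otimes n}]$ and $\cM_x\omega=\{n_x,\omega\}$, and let $\mathcal A$ be the linear map in the drift of \eqref{e.sme}. A superscript indicates the tensor factor on which a map acts. By It\^o's formula,
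\begin{equation}\label{e.hier}
\begin{aligned}
\partial_tQ_n=\sum_i\mathcal A^{(i)}Q_n+\sum_x\sum_{i<j\le n}\Big[&\cM_x^{(i)}\cM_x^{(j)}Q_n-(\cM_x^{(i)}+\cM_x^{(j)})\Tr_{n+1}\cM_x^{(n+1)}Q_{n+1}\\
&+\Tr_{n+1,n+2}\cM_x^{(n+1)}\cM_x^{(n+2)}Q_{n+2}\Big].
\end{aligned}
\end{equation}
As in \cite[Theorem 1.1]{GH}, level $n$ is coupled to levels $n+1$ and $n+2$. We work with the projections of \eqref{e.hier} on a few observables, and with the It\^o equations from which they are obtained by averaging.

Testing level $2$ against $N\otimes N$ gives $s'=-4\bfE\Sigma_{00}^2$. Here $\Sigma$ is a nonnegative random matrix with $\bfE\Sigma_{00}=s$. The factorization ansatz $\bfE\Sigma_{00}^2\approx s^2$, analogous to the one discussed in \cite{GH}, would give $s\approx1/(4t)$, which is the critical phase. We show that the ansatz fails by an unbounded factor. The number $t^2\bfE\Sigma_{00}^2$, averaged in time, is bounded, and it is the total mass of a positive spectral measure. We prove that each dyadic length scale below $t$ contributes at least $c(ts)^{54}$ to this mass. Since there are about $\log t$ such scales, $ts$ must be small.

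We add some comments on the scope of the results.

\begin{remark}
The area law predicted in \cite{CTD,PPGM,FPBN} is stronger than Theorem~\ref{t.ent}, and we do not prove it. Nor do we treat the von Neumann entropy $\alpha=1$. We have not tried to optimize the exponents.
\end{remark}

\begin{remark}
After a change of gauge, the correlation matrix of the chain is real. This is used in an essential way in \eqref{e.qv}, and the proof does not cover generic complex hopping. Gaussianity is essential as well: interacting chains are expected to have a phase with $\cS(k)\asymp|k|$ \cite{BAG}.
\end{remark}

\begin{remark}
The accumulation of a fixed contribution at every scale is the weak localization mechanism predicted in \cite{PPGM,FPBN}. On the technical side, It\^o's formula for a normalized solution was applied to polymer localization by Carmona and Hu \cite{CH} before \cite{GH}. The corrector in Section~\ref{s.sum} is a standard device from homogenization. The repeated use in Section~\ref{s.main} of the principle that a small semimartingale has small quadratic variation is in the spirit of Norris's lemma \cite{No}.
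\end{remark}

\subsubsection*{Organization of the paper}
Section~\ref{s.lin} rewrites \eqref{e.sme} in terms of $L\times L$ matrices. Section~\ref{s.sum} proves a sum rule. Theorem~\ref{t.main} is proved in Section~\ref{s.main}, and Theorems~\ref{t.sf} and \ref{t.ent} in Section~\ref{s.app}. Appendix~\ref{a.basic} collects basic facts on \eqref{e.sme}, and Appendix~\ref{a.ito} contains the It\^o computations.

\subsection{Notation and conventions}

(i) We identify $\Z_L$ with $\Z\cap(-L/2,L/2]$, and $|x|$ is the distance to $0$ on the ring.

(ii) A function on $\Z_L$ is identified with the corresponding diagonal matrix. We write $e_k(x)=e^{ikx}$ and $\hat f(k)=\sum_xf_xe^{-ikx}$.

(iii) $P_x$ is the projection on site $x$, and $\diag X=\sum_xP_xXP_x$. The Hilbert--Schmidt norm is $\|\cdot\|$ and the operator norm is $\|\cdot\|_{\rm op}$.

(iv) Constants $c,C>0$ may depend on $J$, $\alpha$ and fixed cutoff functions. They never depend on $L$, $\rho$, times or length scales.

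\section{The correlation matrix and a linear stochastic equation}\label{s.lin}

From now on we replace $c_x$ by $i^{-x}c_x$, which is possible because $4$ divides $L$. This leaves $n_x$ unchanged. The one-particle Hamiltonian becomes $iA$, where $A$ is the real antisymmetric matrix
\[
(Af)_x=J(f_{x+1}-f_{x-1}).
\]
Gaussian states, such as $\omega^\rho$ and Slater determinants, stay Gaussian under \eqref{e.sme}. They are determined by the matrix $G_{xy}=\la c_y^\dagger c_x\ra_t$, which satisfies $0\le G\le1$ and
\begin{equation}\label{e.G}
dG=\big([A,G]+\diag G-G\big)dt+\sum_x\big(P_xG+GP_x-2GP_xG\big)dB_x ;
\end{equation}
see Appendix~\ref{a.basic}. For $\hat O=\sum O_{xy}c_x^\dagger c_y$, Wick's rule gives
\begin{equation}\label{e.wick}
\la\hat O\ra_t=\Tr OG,\qquad \Var_t(\hat O)=\cV(O):=\Tr\big[O^\dagger(1-G)OG\big].
\end{equation}

Until the end of Section~\ref{s.main} we take $\omega_0=\omega^\rho$, that is, $G(0)=\rho$. By uniqueness for \eqref{e.G}, the matrix $G$ is real and symmetric, and its law is translation invariant. Define
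\[
U=1-2G,\qquad \Sigma=G(1-G)=\tfrac14(1-U^2).
\]
Then $\|U\|_{\rm op}\le1$, $\Sigma\ge0$ and $s=\bfE\Sigma_{00}$. For a function $f$ on $\Z_L$, put
\[
\cL f(x)=\sum_yG_{xy}^2(f_x-f_y),\qquad \cC f(x)=\big(Gf(1-G)\big)_{xx}=\cL f(x)+f_x\Sigma_{xx}.
\]
Expanding $U=1-2G$ shows that
\begin{equation}\label{e.UfU}
(UfU)_{xx}=f_x-4\,\cC f(x).
\end{equation}

\begin{lemma}\label{l.eq}
We have
\begin{align}
dU&=\big([A,U]+\diag U-U\big)dt-\sum_x(P_x-UP_xU)\,dB_x,\label{e.U}\\
d\Sigma&=\big([A,\Sigma]+U(\diag\Sigma)U-\Sigma\big)dt+\sum_x(UP_x\Sigma+\Sigma P_xU)\,dB_x.\label{e.Sig}
\end{align}
Moreover $\Sigma=VV^\tp$, where the real matrix $V$ solves
\begin{equation}\label{e.V}
dV=(A-\tfrac12)V\,dt+\sum_xUP_xV\,dB_x,\qquad V(0)=\sqrt{\rho(1-\rho)} .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{a.ito}. Taking the trace and the expectation in \eqref{e.Sig}, and using $U^2=1-4\Sigma$, we get
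\begin{equation}\label{e.s}
s'(t)=-4\,\bfE\Sigma_{00}^2\le-4s(t)^2,\qquad\text{and hence}\qquad s(t)\le\frac1{4t}.
\end{equation}

\section{A sum rule}\label{s.sum}

\subsection{A corrected test function}

By \eqref{e.wick}, $L\,\cS_t(k)=\Tr\Sigma+\frac12\|[G,e_k]\|^2$. In particular $\bfE\,\cS_t(k)\ge s(t)$.

\begin{proposition}\label{p.sum}
For all $k\in\Lambda_L$ and $t\ge0$,
\[
\bfE\,\cS_t(k)-s(t)+\int_0^t\bfE|\cL e_k(0)|^2\,dt'\le Ck^2(1+t).
\]
\end{proposition}

\begin{proof}
Let $R=A-e_{-k}Ae_k$. This is a Fourier multiplier with symbol $2iJ(\sin p-\sin(p+k))$. So $R$ is anti-Hermitian, commutes with $A$, and has $\|R\|_{\rm op}\le2J|k|$. We use the test matrix
\[
O=e_k+[e_k,A]=e_k(1+R).
\]
It satisfies $O^\tp=O$ and $O^\dagger O=1+R^\dagger R\ge1$. The correction cancels the terms of order $k$ in the drift:
\begin{equation}\label{e.corr}
[O,A]+\diag O-O=[[e_k,A],A]=e_kR^2 .
\end{equation}

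For any matrix $X$, let $\mu(X)=\Tr X(G-\rho)$. The drift of \eqref{e.sme} vanishes at $\omega^\rho$, so $\bfE\,\omega_t=\omega^\rho$ for all $t$. The law of total variance therefore reads
\begin{equation}\label{e.tot}
\bfE\,\cV(X)+\bfE|\mu(X)|^2=\rho(1-\rho)\|X\|^2 .
\end{equation}
By \eqref{e.G}, \eqref{e.corr} and the symmetry of $G$ and $O$,
\[
d\mu(O)=\mu(e_kR^2)\,dt+2\sum_x\big(GO(1-G)\big)_{xx}\,dB_x .
\]
Set $v=L^{-1}\bfE\,\cV(O)$ and $z=(GO(1-G))_{00}$. By \eqref{e.tot}, $\bfE|\mu(O)\mu(e_kR^2)|\le CLk^2$. Applying It\^o's formula to $|\mu(O)|^2$, and then \eqref{e.tot} and translation invariance, we obtain
\begin{equation}\label{e.v}
v'\le Ck^2-4\,\bfE|z|^2,\qquad v(0)\le s(0)+Ck^2 .
\end{equation}

We now bound $|z|$ from below. Let $w_y=1-\cos ky$, so that $\re O=1-w-[w,A]$. Since $w_0=0$ and $w_{\pm1}\le k^2/2$,
\[
\re z\ge\Sigma_{00}+\big(G(w+[w,A])G\big)_{00}-Jk^2 .
\]
The function $\sqrt w$ is $|k|$-Lipschitz. Hence, for a real vector $u$ with $|u|\le1$,
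\[
|u^\tp[w,A]u|\le2J|k|\sum_y(\sqrt{w_y}+\sqrt{w_{y+1}})|u_yu_{y+1}|\le4J|k|(u^\tp wu)^{1/2}\le\tfrac12u^\tp wu+8J^2k^2 .
\]
Take $u_y=G_{0y}$, for which $u^\tp wu=\re\cL e_k(0)\ge0$. This gives
\[
\re z\ge\Sigma_{00}+\tfrac12\re\cL e_k(0)-Ck^2 .
\]
Also $|\im z-\im\cL e_k(0)|\le\|[e_k,A]\|_{\rm op}\le 2J|k|$. The quantities $\Sigma_{00}$ and $\re\cL e_k(0)$ are nonnegative and bounded, so
\[
|z|^2\ge\Sigma_{00}^2+\tfrac14|\cL e_k(0)|^2-Ck^2 .
\]
Inserting this in \eqref{e.v} and subtracting \eqref{e.s}, we find
\begin{equation}\label{e.vs}
v(t)-s(t)+\int_0^t\bfE|\cL e_k(0)|^2dt'\le Ck^2(1+t).
\end{equation}

Finally, as $G$ and $O$ are symmetric,
\[
\cV(O)=\Tr(O^\dagger O\Sigma)+\tfrac12\|[G,O]\|^2\ge\Tr\Sigma+\tfrac14\|[G,e_k]\|^2-CLk^2 .
\]
Thus $v-s\ge\frac12(\bfE\,\cS_t(k)-s)-Ck^2$, and the proposition follows from \eqref{e.vs}.
\end{proof}

\subsection{Time-averaged bounds}

Fix $4\le T\le L$. Let $\Pb$ and $\E$ refer to the noise together with an independent time $t$ that is uniform on $[T/2,T]$. All processes are evaluated at this time. Set
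\[
\nu_x=T\Sigma_{xx},\qquad\delta=Ts(T)\in[0,\tfrac14].
\]
By \eqref{e.s} and Proposition~\ref{p.sum},
\begin{equation}\label{e.mom}
\E\nu_x\ge\delta,\qquad\E\nu_x^2\le\tfrac T2s(T/2)\le\tfrac14,\qquad\E|\cL e_k(x)|^2\le Ck^2 .
\end{equation}

We will use test functions $f_x=\varphi(x/r)$, with $\varphi\in C_c^\infty(-1,1)$ fixed and $1\le r\le T/4$. Three summations by parts give
\begin{equation}\label{e.fhat}
|\hat f(k)|\le Cr(1+r|k|)^{-3},\qquad k\in\Lambda_L .
\end{equation}

\begin{lemma}\label{l.avg}
(i) For $d\ge1$, the tail $\Theta_d(x)=\sum_{y:|y-x|\ge d}G_{xy}^2$ satisfies $\E\Theta_d(x)^2\le Cd^{-2}$.

(ii) For $f$ as above,
\[
\E\sum_x\big(|\cL f(x)|^2+|\cC f(x)|^2\big)\le\frac Cr,\qquad\E\sum_x\nu_x\big(|\cL f(x)|+|\cC f(x)|\big)\le C .
\]
\end{lemma}

\begin{proof}
(i) Let $n=\lceil L/d\rceil$ and $k_j=2\pi j/L$. For $|y|\ge d$ we have $|\sum_{j=0}^{n-1}e^{ik_jy}|\le L/(2|y|)\le n/2$. Hence
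\[
\Theta_d(0)\le\frac2n\sum_{j=0}^{n-1}\re\cL e_{k_j}(0).
\]
Since $0\le k_j\le2\pi/d$, the claim follows from \eqref{e.mom}.

(ii) By Fourier inversion, \eqref{e.mom} and \eqref{e.fhat},
\[
(\E|\cL f(x)|^2)^{1/2}\le\frac CL\sum_k|k||\hat f(k)|\le\frac Cr .
\]
This controls the terms with $|x|<2r$ in both sums for $\cL f$.

For $|x|\ge2r$ we have $|\cL f(x)|\le Cg_x$, where $g_x=\sum_{|y|<r}G_{xy}^2\le\Theta_r(x)$. Let $\zeta_x$ be either $\nu_x$ or $\Theta_r(x)$. Translation invariance gives $\E[\zeta_xG_{xy}^2]=\E[\zeta_0G_{0,y-x}^2]$, so
\[
\E\sum_{|x|\ge2r}\zeta_xg_x\le3r\,\E[\zeta_0\Theta_r(0)]\le C(\E\zeta_0^2)^{1/2}.
\]
The two choices of $\zeta$ give the two bounds for $\cL f$. The bounds for $\cC f=\cL f+f\nu/T$ then follow from \eqref{e.mom} and $r\le T$.
\end{proof}

\section{Decay of the charge variance: proof of Theorem~\ref{t.main}}\label{s.main}

\subsection{The main inequality and its application}

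Fix $\varphi_0,\varphi_1\in C_c^\infty(-1,1)$ such that $\varphi_0$ is odd and nonzero, and $|\varphi_0|\le\varphi_1\le1$. Put
\[
b_x=\varphi_0(x/r),\qquad\chi_x=\varphi_1(x/r).
\]
There are $r_0\ge1$ and $a>0$ such that $\sum_xb_x^2\ge4ar$ whenever $r_0\le r\le L/4$. We call $r$ \emph{admissible} if $r\ge r_0$ and $r=2^{-j}T$ for an integer $j\ge2$.

\begin{proposition}\label{p.key}
For every admissible $r$,
\[
\E\sum_{x,y}b_xb_y(T\Sigma_{xy})^2\ge c\,\delta^{54}r^2 .
\]
\end{proposition}

We first deduce the theorem from this inequality.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Since $\Sigma\ge0$, the Schur product theorem shows that $F(x-y)=\E(T\Sigma_{xy})^2$ is positive definite. Thus $F=\sum_kF_ke_k$ with $F_k\ge0$, and
\[
\sum_kF_k=F(0)=\E\nu_0^2\le\tfrac14 .
\]
Proposition~\ref{p.key} states that $\sum_kF_k\,r^{-2}|\hat b(k)|^2\ge c\delta^{54}$. Because $b$ is odd, \eqref{e.fhat} gives
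\[
r^{-1}|\hat b(k)|\le C\min\{r|k|,(r|k|)^{-1}\}.
\]
Hence the sum of $r^{-2}|\hat b(k)|^2$ over admissible $r$ is bounded uniformly in $k$. For large $T$ there are at least $c\log T$ admissible scales. Summing over them yields $\delta^{54}\log T\le C$, which is the claim at time $T$. Bounded times are covered by \eqref{e.s}.
\end{proof}

\subsection{Proof of the main inequality}

Assume $\delta>0$ and fix an admissible $r$. We multiply the solution of \eqref{e.V} by $\sqrt T$ and keep the name $V$. Then $VV^\tp=T\Sigma$, and the rows $V_x$ satisfy $|V_x|^2=\nu_x$. Define
\[
\psi=UbV,\qquad Y=V^\tp bV,\qquad Z=\Tr V^\tp bUbV,\qquad m=\sum_x\chi_x\nu_x .
\]
The left side in Proposition~\ref{p.key} is $\E\|Y\|^2$. We also introduce
\begin{equation}\label{e.kappa}
\kappa_x=|\psi_x|^2-b_x^2\nu_x+2V_x\cdot(Ub\psi)_x,\qquad D_1=\sum_x\nu_x|\psi_x|^2,\qquad D_2=\sum_x\kappa_x^2 .
\end{equation}
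From $\|U\|_{\rm op}\le1$ and $|b|\le\chi\le1$,
\begin{equation}\label{e.m}
\|Y\|\le m,\qquad|Z|\le m,\qquad\|Ub\psi\|^2\le\|bV\|^2\le m .
\end{equation}
Writing $Z=\sum_xb_xV_x\cdot\psi_x$, and using $U^2=1-4VV^\tp/T$, we also get
\begin{equation}\label{e.Zpsi}
|Z|\le(3rD_1)^{1/2},\qquad\|\psi\|^2=\|bV\|^2-\tfrac4T\|Y\|^2 .
\end{equation}

The argument runs as follows. Suppose $Y$ is typically small. Then so is its quadratic variation, which controls $D_1$. This makes $Z$ small, and hence also its quadratic variation $D_2$. Now $D_1$ bounds $\psi$ where $\nu$ is not small, and $D_2$ bounds $\psi$ where $\nu$ is small. So $\psi$ is small, which contradicts the second relation in \eqref{e.Zpsi}.

The first lemma is proved in Appendix~\ref{a.ito}.

\begin{lemma}\label{l.ito}
The processes $Y,Z,m$ are It\^o processes, and
\[
dY=\alpha_Ydt+\sum_x(V_x^\tp\psi_x+\psi_x^\tp V_x)\,dB_x,\qquad dZ=\alpha_Zdt+\sum_x\kappa_x\,dB_x .
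\]
With $h=r^{-1}\sum_{|x|\le r+1}\nu_x$, the three drifts satisfy
\begin{align*}
\|\alpha_Y\|+|\alpha_m|&\le Ch+4\sum_x\nu_x\big(|\cC b(x)|+|\cC\chi(x)|\big),\\
|\alpha_Z|&\le Ch+4\sum_x\nu_x\Big(2|\cL b(x)|+|\cL(b^2)(x)|+\frac{b_x^2\nu_x}{T}\Big)\\
&\qquad+8D_1^{1/2}\Big[\sum_x\Big(|\cC b(x)|+\frac{|b_x|\nu_x}{T}\Big)^2\Big]^{1/2}.
\end{align*}
\end{lemma}

Because $V_x$ and $\psi_x$ are real vectors, the rate of quadratic variation of $Y$ is
\begin{equation}\label{e.qv}
\sum_x\|V_x^\tp\psi_x+\psi_x^\tp V_x\|^2=2\sum_x\big(\nu_x|\psi_x|^2+(V_x\cdot\psi_x)^2\big)\ge2D_1 .
\end{equation}
By Lemma~\ref{l.avg} and \eqref{e.mom},
\begin{equation}\label{e.drift}
\E\|\alpha_Y\|+\E|\alpha_m|\le C .
\end{equation}

We localize in time. Divide $[T/2,T]$ into windows $[t_0,t_0+r]$, and let $M\ge1$. In each window, let $\tau$ be the first time at which $m\ge Mr$, or $t_0+r$ if there is no such time. Let $\cG$ be the event that the random time $t$ is smaller than the stopping time of its window. On $\cG$ we have $m\le Mr$.

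For fixed $L$ and $T$ all coefficients are bounded, so the stochastic integrals below are martingales. By \eqref{e.s}, $\bfE\,m(t_0)\le Cr$. Since $m\ge0$, optional stopping gives
\[
Mr\,\mathbf P(\tau<t_0+r)\le\bfE\,m(\tau)\le Cr+\bfE\int_{t_0}^{t_0+r}|\alpha_m|\,dt .
\]
Averaging over the windows and using \eqref{e.drift}, we obtain
\begin{equation}\label{e.good}
\Pb(\cG^c)\le C/M .
\end{equation}

\begin{lemma}\label{l.occ}
For every $\eps>0$,
\[
\E\big[D_1\1_{\cG\cap\{\|Y\|\le\eps\}}\big]\le CM\eps,\qquad\E\big[D_2\1_{\cG\cap\{|Z|\le\eps\}}\big]\le CM\eps .
\]
\end{lemma}

\begin{proof}
Let $X$ be $Y$ or $Z$, viewed as a process in a Euclidean space, and write $dX=\alpha_Xdt+\sum_x\sigma_xdB_x$. The function $\Phi(X)=(\eps^2+|X|^2)^{1/2}$ is convex and $1$-Lipschitz. Its Hessian is at least $\eps^2\Phi^{-3}$ times the identity, hence at least $(2\sqrt2\,\eps)^{-1}$ on $\{|X|\le\eps\}$. By \eqref{e.m}, $\Phi(X_\tau)-\Phi(X_{t_0})\le Mr$. We apply It\^o's formula on $[t_0,\tau]$, divide by $r$ and average over the windows. This gives
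\begin{equation}\label{e.occ}
\E\Big[\1_{\cG\cap\{|X|\le\eps\}}\sum_x|\sigma_x|^2\Big]\le6\eps\big(M+\E[\1_\cG|\alpha_X|]\big).
\end{equation}

For $X=Y$, the first claim follows from \eqref{e.qv} and \eqref{e.drift}. The choice $\eps=Mr$ in it gives $\E[\1_\cG D_1]\le CM^2r$. By Lemmas~\ref{l.ito} and \ref{l.avg}, \eqref{e.mom} and the Cauchy--Schwarz inequality,
\[
\E[\1_\cG|\alpha_Z|]\le C+C(M^2r)^{1/2}r^{-1/2}\le CM .
\]
The second claim is now \eqref{e.occ} for $X=Z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
We have $\|bV\|^2=\sum_xb_x^2\nu_x$. By \eqref{e.mom} and the Paley--Zygmund inequality, the event
\[
\mathcal F_0=\{\|bV\|^2\ge2a\delta r\}
\]
has probability at least $\delta^2$. For $K\ge2$, let $\Xi=\sum_{|y|<r}\sum_{|x|\ge Kr}G_{xy}^2$. Lemma~\ref{l.avg}(i) gives $\E\Xi\le C/K$.

Given $\theta,\eta_1,\eta_2>0$, consider four exceptional events. Their probabilities are bounded by \eqref{e.good}, Markov's inequality and Lemma~\ref{l.occ}:
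\begin{align*}
\mathcal F_1&=\cG^c,&\Pb(\mathcal F_1)&\le C/M,\\
\mathcal F_2&=\{\Xi>a\delta/(8M)\},&\Pb(\mathcal F_2)&\le CM/(K\delta),\\
\mathcal F_3&=\cG\cap\{\|Y\|\le\theta r,\ D_1>\eta_1r\},&\Pb(\mathcal F_3)&\le CM\theta/\eta_1,\\
\mathcal F_4&=\cG\cap\{|Z|\le\sqrt{3\eta_1}\,r,\ D_2>\eta_2r\},&\Pb(\mathcal F_4)&\le CM\sqrt{\eta_1}/\eta_2 .
\end{align*}

Suppose that $\mathcal F_0$ occurs, that none of $\mathcal F_1,\dots,\mathcal F_4$ does, and that $\|Y\|\le\theta r$. Then $m\le Mr$ and $D_1\le\eta_1r$. By \eqref{e.Zpsi}, $|Z|\le\sqrt{3\eta_1}\,r$, and therefore $D_2\le\eta_2r$.

We bound $\|\psi\|^2$ from above. For $|x|\ge Kr$ we have $\psi_x=-2\sum_{|y|<r}G_{xy}b_yV_y$. By the Cauchy--Schwarz inequality,
\[
\sum_{|x|\ge Kr}|\psi_x|^2\le4\Xi\|bV\|^2\le\tfrac12a\delta r .
\]
At most $3Kr$ sites remain. Let $\lambda>0$. If $\nu_x\ge\lambda$, then $|\psi_x|^2\le\lambda^{-1}\nu_x|\psi_x|^2$. If $\nu_x<\lambda$, then \eqref{e.kappa} gives
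\[
|\psi_x|^2\le|\kappa_x|+\lambda+2\sqrt\lambda\,|(Ub\psi)_x| .
\]
Summing these bounds and using \eqref{e.m}, we get
\[
\|\psi\|^2\le\Big(\tfrac12a\delta+\frac{\eta_1}{\lambda}+\sqrt{3K\eta_2}+3K\lambda+2\sqrt{3KM\lambda}\Big)r .
\]
On the other hand, \eqref{e.Zpsi} and $r\le T/4$ give $\|\psi\|^2\ge(2a\delta-\theta^2)r$. Hence
\begin{equation}\label{e.contra}
\tfrac32a\delta\le\theta^2+\frac{\eta_1}{\lambda}+\sqrt{3K\eta_2}+3K\lambda+2\sqrt{3KM\lambda}.
\end{equation}

We now choose the parameters in the order
\[
M=C_1\delta^{-2},\quad K=C_2\delta^{-5},\quad\lambda=c_3\delta^9,\quad\eta_2=c_3\delta^7,\quad\eta_1=c_4\delta^{22},\quad\theta=c_5\delta^{26}.
\]
Here $C_1,C_2$ are large and $c_3,c_4,c_5$ are small, each in terms of the preceding constants and independently of $\delta$. We can then arrange that $\Pb(\mathcal F_j)\le\delta^2/6$ for $j=1,\dots,4$, and that each of the five terms on the right of \eqref{e.contra} is at most $a\delta/5$. With this choice \eqref{e.contra} is false.

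Therefore $\|Y\|>\theta r$ on $\mathcal F_0\setminus(\mathcal F_1\cup\dots\cup\mathcal F_4)$. This event has probability at least $\delta^2/3$, so
\[
\E\|Y\|^2\ge\tfrac13\delta^2\theta^2r^2=c\,\delta^{54}r^2 .\qedhere
\]
\end{proof}

\section{Correlations and entanglement: proofs of Theorems~\ref{t.sf} and \ref{t.ent}}\label{s.app}

Let $W_{k,T}(\omega)$ be the value of $\bfE\,\cS_T(k)$ for the solution of \eqref{e.sme} started from $\omega$. By Lemma~\ref{l.conc}, it is concave and upper semicontinuous in $\omega$. Theorem~\ref{t.main} and Proposition~\ref{p.sum} give, uniformly in $\rho$,
\begin{equation}\label{e.W}
W_{k,T}(\omega^\rho)\le\frac{C}{T(\log T)^{1/54}}+Ck^2T,\qquad2\le T\le L .
\end{equation}
For $0<|k|\le k_0$, with $k_0\le\frac12$ a small absolute constant, set
\[
T_k=|k|^{-1}\big(\log(1/|k|)\big)^{-1/108}\in[2,1/|k|].
\]
Then
\begin{equation}\label{e.Wk}
W_{k,T_k}(\omega^\rho)\le C|k|\big(\log(1/|k|)\big)^{-1/108}.
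\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.sf}]
We have $\bfE\,\omega_t=\omega^\rho$ for all $t$. By the Markov property and Jensen's inequality,
\begin{equation}\label{e.jensen}
\bfE\,\cS_t(k)=\bfE\,W_{k,T}(\omega_{t-T})\le W_{k,T}(\omega^\rho),\qquad t\ge T .
\end{equation}
For $|k|\le k_0$ we take $T=T_k$ and use \eqref{e.Wk}. For $|k|>k_0$ we take $T=0$, for which the right side equals $\rho(1-\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ent}]
In both parts the state is Gaussian. Let $G_I$ be the restriction of $G$ to $I$. By \cite{Pe},
\[
S_\alpha(t,I)=\frac1{1-\alpha}\Tr\log\big(G_I^\alpha+(1-G_I)^\alpha\big)\le C\Tr G_I(1-G_I)=C\,\cV(\1_I),
\]
where the inequality uses $\alpha>1$. Averaging over translations,
\begin{equation}\label{e.SA}
\frac1L\sum_xS_\alpha(t,I+x)\le\frac CL\sum_{k\in\Lambda_L}|\hat\1_I(k)|^2\cS_t(k).
\end{equation}
Recall that $L^{-1}\sum_k|\hat\1_I(k)|^2=\ell$ and $|\hat\1_I(k)|\le\pi/|k|$.

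To each $k$ we assign a time $T(k)\le\ell$, as follows.
\begin{itemize}
\item If $|k|<1/\ell$, let $T(k)=\ell$. Then $W_{k,T(k)}(\omega^\rho)\le C/\ell$ by \eqref{e.W}.
\item If $1/\ell\le|k|\le k_0$, let $T(k)=T_k$, so that \eqref{e.Wk} applies.
\item For the remaining $k$, let $T(k)=0$. Then $W_{k,T(k)}(\omega^\rho)\le\frac14$.
\end{itemize}
These bounds give
\begin{equation}\label{e.sumk}
\frac1L\sum_k|\hat\1_I(k)|^2W_{k,T(k)}(\omega^\rho)\le C+\frac CL\sum_{1/\ell\le|k|\le k_0}\frac{(\log(1/|k|))^{-1/108}}{|k|}\le C(\log\ell)^{107/108}.
\end{equation}
Part (i) follows from \eqref{e.jensen}, \eqref{e.SA}, \eqref{e.sumk} and translation invariance.

For part (ii), let $n$ be the number of particles and take $\rho=n/L$. By \eqref{e.SA} and \eqref{e.sumk}, it suffices to prove that
\begin{equation}\label{e.can}
\limsup_{t\to\infty}\bfE\,\cS_t(k)\le W_{k,T}(\omega^\rho)+Ce^{CT}L^{-1/4}\qquad\text{for all }k\text{ and }T .
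\end{equation}
Let $\pi_j$ be the normalized projection on the $j$-particle sector. By Lemma~\ref{l.erg}, $\bfE\,\omega_t\to\pi_n$.

We add a particle to a $j$-particle Slater determinant $\omega$ as follows. Choose $x$ with probability $(1-G_{xx})/(L-j)$, and pass to $c_x^\dagger\omega c_x/(1-G_{xx})$. The result is a Slater determinant, and $G$ has increased by a projection of rank one. On average this operation is the linear map $\omega\mapsto(L-j)^{-1}\sum_xc_x^\dagger\omega c_x$, which sends $\pi_j$ to $\pi_{j+1}$. Removing a particle is symmetric.

Let $n'$ be an independent Binomial$(L,\rho)$ variable. Add particles to $\omega_t$, or remove them, until there are $n'$, and call the result $\omega_t'$. Its correlation matrix $G'$ satisfies $\|G-G'\|^2=|n-n'|$, so $\bfE\|G-G'\|\le L^{1/4}$. Moreover,
\[
\bfE\,\omega_t'\to\sum_j\mathbf P(n'=j)\,\pi_j=\omega^\rho\qquad\text{as }t\to\infty .
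\]
By Lemma~\ref{l.lip} and concavity,
\[
\bfE\,\cS_{t+T}(k)=\bfE\,W_{k,T}(\omega_t)\le W_{k,T}(\bfE\,\omega_t')+Ce^{CT}L^{-1/4}.
\]
Upper semicontinuity now gives \eqref{e.can}.
\end{proof}

\appendix

\section{Basics about the stochastic master equation}\label{a.basic}

We recall the linear representation of \eqref{e.sme}; see \cite{BG}. Let $(\xi_x)$ be independent Brownian motions under a reference measure with expectation $\bfE_0$, and solve
\[
d\cK=(-iH-\tfrac12N)\cK\,dt+\sum_xn_x\cK\,d\xi_x,\qquad\cK_0=1 .
\]
Reweight the reference measure by the martingale $\Tr\cK_t\omega_0\cK_t^\dagger$. Then
\[
\omega_t=\frac{\cK_t\omega_0\cK_t^\dagger}{\Tr\cK_t\omega_0\cK_t^\dagger}
\]
solves \eqref{e.sme}, with the Brownian motions $B_x=\xi_x-2\int\la n_x\ra\,dt$.

Since $n_x^2=n_x$, the Stratonovich form of the equation for $\cK$ is quadratic in the fermions. So $\cK_t$ is the second quantization of an invertible matrix, and it preserves Gaussian states and Slater determinants. By Wick's rule,
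\[
\la\{n_x,c_y^\dagger c_z\}\ra-2\la n_x\ra\la c_y^\dagger c_z\ra=\big(GP_x(1-G)+(1-G)P_xG\big)_{zy}.
\]
Together with $\frac12\sum_x[n_x,[n_x,c_y^\dagger c_z]]=\1_{y\ne z}\,c_y^\dagger c_z$, this gives \eqref{e.G}.

\begin{lemma}\label{l.conc}
The map $\omega\mapsto W_{k,T}(\omega)$ is concave and upper semicontinuous.
\end{lemma}

\begin{proof}
Let $X=\sum_xe^{ikx}n_x$. A variance is the smallest mean square deviation from a constant. Hence
\[
L\,W_{k,T}(\omega)=\inf_\phi\bfE_0\Tr\big[(X-\phi)^\dagger(X-\phi)\,\cK_T\omega\cK_T^\dagger\big],
\]
where $\phi$ ranges over bounded complex functions of $\xi$ on $[0,T]$. This is an infimum of continuous linear functions of $\omega$.
\end{proof}

\begin{lemma}\label{l.erg}
If $\omega_0$ is supported on the $n$-particle sector, then $\bfE\,\omega_t\to\pi_n$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The mean $\bar\omega=\bfE\,\omega_t$ solves $\partial_t\bar\omega=\mathcal A\bar\omega$, and $\partial_t\|\bar\omega\|^2=-\sum_x\|[n_x,\bar\omega]\|^2$. By LaSalle's principle, the limit set consists of trajectories that stay diagonal in the occupation basis. On such a trajectory $[H,\bar\omega]$ is diagonal. But the commutator with a diagonal matrix has zero diagonal, so $[H,\bar\omega]=0$. Any two $n$-particle configurations are connected by hops, and therefore $\bar\omega=\pi_n$.
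\end{proof}

\begin{lemma}\label{l.lip}
For Gaussian states $\omega,\omega'$ with correlation matrices $G,G'$,
\[
|W_{k,T}(\omega)-W_{k,T}(\omega')|\le Ce^{CT}L^{-1/2}\|G-G'\| .
\]
\end{lemma}

\begin{proof}
Solve \eqref{e.G} from both initial conditions with the same noise, and let $\Delta$ be the difference of the solutions. The drift does not increase $\|\Delta\|^2$. The coefficient of $dB_x$ in $d\Delta$ is
\[
P_x\Delta+\Delta P_x-2\Delta P_xG-2G'P_x\Delta ,
\]
and the squared norms of these matrices sum to at most $36\|\Delta\|^2$. Thus $\bfE\|\Delta(T)\|^2\le e^{36T}\|\Delta(0)\|^2$. It remains to note that $\cS(k)=L^{-1}\Tr(G-e_{-k}Ge_kG)$ is a $3L^{-1/2}$-Lipschitz function on $\{0\le G\le1\}$.
\end{proof}

\section{Proofs of Lemmas~\ref{l.eq} and \ref{l.ito}}\label{a.ito}

\begin{proof}[Proof of Lemma~\ref{l.eq}]
The identity $P_xG+GP_x-2GP_xG=\frac12(P_x-UP_xU)$ turns \eqref{e.G} into \eqref{e.U}. We apply It\^o's formula to $\Sigma=\frac14(1-U^2)$. The coefficient of $dB_x$ is
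\[
\tfrac14\{U,P_x-UP_xU\}=UP_x\Sigma+\Sigma P_xU .
\]
For the drift we use
\[
\sum_x(P_x-UP_xU)^2=1-\{U,\diag U\}+U^2-4U(\diag\Sigma)U .
\]
Adding $[A,U^2]+\{U,\diag U\}-2U^2$ and multiplying by $-\frac14$ gives the drift in \eqref{e.Sig}. Finally, It\^o's formula shows that $VV^\tp$ solves the linear equation \eqref{e.Sig} with the same initial value. Hence $VV^\tp=\Sigma$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.ito}]
For a real function $f$, equations \eqref{e.V} and \eqref{e.UfU} give
\[
d(V^\tp fV)=V^\tp\big([f,A]-4\,\cC f\big)V\,dt+\sum_xV^\tp(P_xUf+fUP_x)V\,dB_x .
\]
For $f=b$ or $f=\chi$, the entries of $[f,A]$ are $O(1/r)$. They vanish except between neighboring sites in $\{|x|\le r+1\}$. The matrix $V_x^\tp V_y$ has trace norm $\sqrt{\nu_x\nu_y}$. This proves the statements about $Y$ and about $m=\Tr V^\tp\chi V$.

Next write $Z=T\Tr(\Sigma\,bUb)$, and use \eqref{e.U} and \eqref{e.Sig}. The coefficient of $dB_x$ is
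\[
T\big[2(\Sigma bUbU)_{xx}-b_x^2\Sigma_{xx}+(Ub\Sigma bU)_{xx}\big]=\kappa_x .
\]
The terms of the drift that contain $A$ add up to
\[
T\Tr\Sigma\big([b,A]Ub+bU[b,A]\big)=2\Tr\big(\psi^\tp[b,A]V\big).
\]
Their absolute value is at most $2\|[b,A]V\|\,\|bV\|\le C(h/r)^{1/2}(rh)^{1/2}=Ch$.

The rest of the drift of $Z/T$ has three parts, coming from $d\Sigma$, from $dU$ and from their covariation. In this order, they are
\begin{gather*}
\sum_x\big[\Sigma_{xx}(UbUbU)_{xx}-b_x(\Sigma bU)_{xx}\big],\qquad
\sum_x\big[b_x^2\Sigma_{xx}U_{xx}-b_x(\Sigma bU)_{xx}\big],\\
2\sum_x\big[(\Sigma bU)_{xx}(UbU)_{xx}-b_x^2\Sigma_{xx}U_{xx}\big].
\end{gather*}
We have $T(\Sigma bU)_{xx}=V_x\cdot\psi_x$. By \eqref{e.UfU}, the three parts contribute
\begin{equation}\label{e.aZ}
\sum_x\nu_x\big[(UbUbU)_{xx}-b_x^2U_{xx}\big]-8\sum_x(V_x\cdot\psi_x)\,\cC b(x)
\end{equation}
to $\alpha_Z$.

Fix $x$ and let $\beta=b-b_x$, a function that vanishes at $x$. Substituting $b=b_x+\beta$ and $U^2=1-4\Sigma$, we find
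\[
(UbUbU)_{xx}-b_x^2U_{xx}=4b_x^2(U\Sigma)_{xx}-8b_x(Ub\Sigma)_{xx}+(U\beta U\beta U)_{xx}.
\]
Since $U$ commutes with $\Sigma$, we have $|(U\Sigma)_{xx}|\le\nu_x/T$. Also $|(Ub\Sigma)_{xx}|\le\sqrt{\nu_x}\,|\psi_x|/T$, and
\[
|(U\beta U\beta U)_{xx}|\le4\sum_yG_{xy}^2(b_x-b_y)^2=4\big(2b_x\cL b(x)-\cL(b^2)(x)\big).
\]
Inserting these bounds in \eqref{e.aZ} and applying the Cauchy--Schwarz inequality gives the estimate on $\alpha_Z$.
\end{proof}

\end{document}
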